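# Graph Collision Is Polynomially Harder than Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Graph Collision problem we know an $n$-vertex graph, we can query which vertices are marked, and we must decide whether some edge has two marked endpoints. Since the problem was introduced in 2003, it has been open whether $n^{1/2+o(1)}$ quantum queries always suffice. The best lower bound to date is $\Omega(\sqrt{n\log n})$.

We answer this question in the negative. We construct bipartite graphs on which Graph Collision requires $\Omega(n^{1/2+c})$ quantum queries, for a small absolute constant $c>0$. For these graphs our bound is tight up to logarithmic factors. The construction overlays polynomially many easy instances on one vertex set, using a Nisan–Wigderson design. The analysis combines the polynomial method with the Mayer expansion from statistical mechanics.

## 1 Introduction

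Few problems in quantum query complexity are as easy to state as *Graph Collision*. A graph $G=(V,E)$ on $n$ vertices is known in advance. The input is a set $X\subseteq V$ of *marked* vertices, accessible through membership queries. The task is to decide whether there is a *collision*, meaning an edge with both endpoints in $X$. We write $Q(\mathrm{GC}_G)$ for the bounded-error quantum query complexity of this task.

Magniez, Santha and Szegedy [15] introduced the problem as a subroutine for triangle finding, and it has also been used for Boolean matrix multiplication [14]. It is the same as evaluating a monotone 2-DNF formula, so it is the first step beyond computing OR.

Grover search computes OR with $\Theta(\sqrt n)$ queries, while a quantum walk solves Graph Collision with $O(n^{2/3})$ queries [15]. The latter bound is tight for Element Distinctness [1]. That lower bound does not carry over, because Graph Collision lets us search the neighborhood of a marked vertex directly. This leaves the following question.

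**Question 1.** *Can Graph Collision be solved with $n^{1/2+o(1)}$ quantum queries on every $n$-vertex graph?*

**Previous Bounds.** Work on this question has taken three directions.

1. *Algorithms for special graphs.* Jeffery, Kothari and Magniez [14] use $\widetilde O(\sqrt n+\sqrt{\bar m})$ queries for bipartite graphs with $\bar m$ missing edges. Belovs [4] uses $O(\sqrt n\,\alpha^{1/6})$ queries, where $\alpha$ is the independence number. Gavinsky and Ito [11] use $O(\sqrt n+\sqrt{\alpha^*})$ queries, where $\alpha^*$ is the largest total degree of an independent set.
2. *Lower bounds for larger certificates.* Sherstov [21] showed that DNFs of large constant width have nearly linear approximate degree. Gilani and Zhou [12] obtained exponents above $1/2$ for detecting a larger marked clique instead of an edge. Cornelissen, Gilani and Zhou [10] proved an $\Omega(n^{13/12})$ bound for triangle finding.
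3. *Lower bounds for Graph Collision itself.* The positive-weight adversary method cannot go beyond $O(\sqrt n)$, because of the certificate barrier [22, 24]. The bound inherited from OR was improved only recently, to $\Omega(\sqrt{n\log n})$, by Cornelissen, Gilani, Kintali, Le Gall, Patro and Zhou [8]. They apply the general adversary bound to a point–line incidence graph. Theirs is the closest earlier result.

### 1.1 Our Results

We show that the answer to Question 1 is no.

**Theorem 1 (Polynomial Lower Bound for Graph Collision).** *For every sufficiently large $n$ there is an $n$-vertex bipartite graph $G$, constructible in time $\mathrm{poly}(n)$, such that*
$$Q(\mathrm{GC}_G)=\Omega\!\left(\frac{n^{1/2+1/57600}}{\log^2 n}\right).$$
*The same graph satisfies $Q(\mathrm{GC}_G)=O(n^{1/2+1/57600})$.*

The theorem makes conditional lower bounds based on Graph Collision polynomially strong. For example, Cornelissen, Gilani and Patro [9] show that detecting a 5-cycle through a given vertex takes $\Omega(\sqrt n\cdot Q(\mathrm{GC}_G))$ queries, for every $n$-vertex $G$. This is now $\Omega(n^{1.00001})$. The analogous reduction to triangle finding [2] yields less than the bound in [10].

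We have not optimized the constant $1/57600$, and we do not determine the worst-case exponent of Graph Collision. One step of the proof (Claim 1) follows the algorithm query by query, so we do not claim the same bound for approximate degree.

### 1.2 On the Choice of Hard Inputs

On a disjoint union of bicliques, Graph Collision is a read-once formula and costs $\Theta(\sqrt n)$ queries. Our graph is the union of $q=n^{\Omega(1)}$ such graphs *on the same vertex set*. We call them the *types*, and we call their bicliques *cells*. Searching over the types costs $O(\sqrt{qn})$ queries, and we show that this is essentially optimal.

The natural attempt is to choose a hard input for each type and mark the union. This fails, since the marks meant for one type collide in the cells of other types. The algorithm of [11] shows that some such difficulty is unavoidable: a hard graph must have independent sets of total degree polynomially larger than $n$.

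We therefore place the marks in *bundles*. The marks of a bundle are scattered over many cells of its own type, but they meet only a few cells of every other type. These few cells form the *shadow* of the bundle. Keeping all other marks out of the shadows removes the unwanted collisions and discards only a small fraction of the marks. The price is that the bundles become dependent, and most of the proof goes into controlling this dependence.

### 1.3 Outline

Section 2 collects the standard tools. Section 3 proves a growth bound for bounded polynomials. Section 4 constructs the graph and the input distributions, and Section 5 proves Theorem 1.

## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$ and identify sets with their indicator vectors. The *degree* of a function on subsets is the degree of its multilinear polynomial.

A query to $X\subseteq V$ is the unitary $O_X=I-2P_X$. Here $P_X=\sum_{v\in X}P_v$, and the $P_v$ are fixed, pairwise orthogonal projectors. A $T$-query algorithm starts in a fixed unit vector $\psi_0$ and computes $\psi_{\tau+1}(X)=U_\tau O_X\psi_\tau(X)$ for fixed unitaries $U_\tau$. It accepts with probability $\|\Pi\psi_T(X)\|^2$ for a fixed projector $\Pi$. Every coordinate of $\psi_\tau$ has degree at most $\tau$ [3].

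Our overall strategy follows the collision lower bounds of Aaronson and Shi [1] and Zhandry [23]. We put the hard inputs into a one-parameter family of distributions and study the acceptance probability as a function of the parameter. We use two classical inequalities; see, e.g., [5].

**Fact 1 (Markov, Bernstein).** *Let $P$ be a complex polynomial of degree at most $\Delta$ with $|P|\le1$ on $[0,1]$.*

* *(a) If $P$ is real, then $|P'|\le 2\Delta^2$ on $[0,1]$.*
* *(b) For every $\zeta\in\mathbb C$ we have $|P(\zeta)|\le\exp(2\Delta\sqrt{|\zeta|})$.*

The usual form of (b) is $|P(\zeta)|\le\max_\pm|x\pm\sqrt{x^2-1}|^\Delta$ with $x=1-2\zeta$. The base of this power is at most $(\sqrt{|\zeta|}+\sqrt{1+|\zeta|})^2\le e^{2\sqrt{|\zeta|}}$.

A *Poisson list of rate $r$* is a list $(a_1,\dots,a_R)$ of i.i.d. samples whose length $R$ is Poisson with mean $r$. The following is a special case of Mecke's formula.

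**Fact 2.** *Let $\mathcal E$ be a Poisson list of rate $r$, and let $a'_1,\dots,a'_k$ be further independent samples. Whenever the expectations converge absolutely,*
$$\mathbb E\sum_{C\subseteq[R],\,|C|=k}F\big(a_C,\,a_{[R]\setminus C}\big)=\frac{r^k}{k!}\,\mathbb E\,F\big((a'_1,\dots,a'_k),\,\mathcal E\big).$$

Indeed, $\binom{k+j}{k}\Pr[R=k+j]=\frac{r^k}{k!}\Pr[R=j]$.

For a graph $\Gamma$, let $u(\Gamma)=\sum_F(-1)^{|F|}$, where $F$ ranges over the edge sets of connected spanning subgraphs. Summing $(-1)^{|F|}$ over *all* edge sets, grouped by their components, gives the Mayer expansion
$$\mathbf 1[\Gamma\text{ has no edges}]=\sum_{\mathcal P}\ \prod_{C\in\mathcal P}u(\Gamma[C]),\tag{1}$$
where $\mathcal P$ ranges over the partitions of the vertex set.

**Fact 3 (Penrose [18]; see also [20]).** *The number of spanning trees of $\Gamma$ is at least $|u(\Gamma)|$.*

## 3 A Growth Bound for Bounded Polynomials

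If every vertex is marked with probability at most $\varphi$, we expect $t$ queries to find about $t\sqrt\varphi$ marks. We need a version of this principle in which marks arrive in correlated groups and probabilities are replaced by complex weights. Like earlier bounds for search [7, 17], it rests on the growth of a polynomial near the end of an interval.

Let $W$ be a finite set with $|W|\ge2$. Consider formal sums $\mu=\sum_{X\subseteq W}\mu_X[X]$ with complex coefficients, multiplied by the rule $[X][Y]=[X\cup Y]$. They form a commutative algebra with unit $1=[\emptyset]$ and submultiplicative norm $\|\mu\|=\sum_X|\mu_X|$. In particular, $e^\mu$ is defined and $\|e^\mu\|\le e^{\|\mu\|}$.

We extend each function $f$ on subsets of $W$ linearly, so that $f(\mu)=\sum_X\mu_Xf(X)$. We call $\mu$ *balanced* if $\sum_X\mu_X=0$. The *load* of $\mu$ at $v\in W$ is
$$\operatorname{load}_v(\mu)=\sum_{X\ni v}|\mu_X|.$$

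**Lemma 1 (Growth Bound).** *Let $f\colon2^W\to\mathbb C$ have degree at most $t$, where $t\ge1$, and suppose that $|f(X)|\le1$ for all $X$. Let $\nu$ be balanced and let $0<\varphi\le1$. Then, for an absolute constant $C$,*
$$|f(e^\nu)|\le3\exp\Big(C\,t\sqrt\varphi\,\log|W|+2\sum_{v:\ \operatorname{load}_v(\nu)>\varphi}\operatorname{load}_v(\nu)\Big).$$

*Proof.* As $\nu$ is balanced, we can write $\nu=\sum_{X\ne\emptyset}\nu_X([X]-1)$.

*Removing the Heavy Elements.* Call $v$ heavy if its load exceeds $\varphi$. Split $\nu=\nu'+\nu''$, where $\nu''$ collects the terms $\nu_X([X]-1)$ for which $X$ contains a heavy element. Then $\|\nu''\|$ is at most twice the total load of the heavy elements, and
$$f(e^\nu)=\sum_Y(e^{\nu''})_Y\,f([Y]e^{\nu'}).$$
Each function $X\mapsto f(X\cup Y)$ satisfies the same hypotheses as $f$. It therefore suffices to treat the case without heavy elements.

*Passing to Four Variables.* Write $\nu_X=\sum_{h=0}^3\mathrm i^h\nu_{X,h}$ with $0\le\nu_{X,h}\le|\nu_X|$. For $\zeta\in\mathbb C^4$ define
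$$F(\zeta)=f\Big(\exp\Big(\frac1\varphi\sum_{h=0}^3\zeta_h\sum_{X\neq\emptyset}\nu_{X,h}([X]-1)\Big)\Big).$$
Then $f(e^\nu)=F(\varphi,\mathrm i\varphi,-\varphi,-\mathrm i\varphi)$. For $c\ge0$, the element $e^{c([X]-1)}=e^{-c}+(1-e^{-c})[X]$ is a probability distribution, and so is any product of such elements. Hence $|F|\le1$ on $[0,1]^4$.

*Approximating by a Polynomial.* Expanding $f$ in the negated variables gives $f=\sum_{|B|\le t}c_Bf_B$, where $f_B(X)=\mathbf 1[X\cap B=\emptyset]$. By Möbius inversion $|c_B|\le2^t$, so $\sum_B|c_B|\le(2|W|+2)^t$. Each $f_B$ is multiplicative on our algebra. Therefore
$$F(\zeta)=\sum_Bc_B\exp\Big(-\sum_{h=0}^3\zeta_h\gamma_{B,h}\Big),\qquad \gamma_{B,h}=\frac1\varphi\sum_{X:\,X\cap B\ne\emptyset}\nu_{X,h}\in[0,t].$$
Let $\widetilde F$ be the Taylor polynomial of $F$ of total degree $\Delta$. If all $|\zeta_h|\le1$, then
$$|F(\zeta)-\widetilde F(\zeta)|\le(2|W|+2)^t\sum_{j>\Delta}\frac{(4t)^j}{j!}\le(2|W|+2)^t\,2^{-\Delta}e^{8t}.$$
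This is at most $1$ for some $\Delta=O(t\log|W|)$. Thus $|\widetilde F|\le2$ on $[0,1]^4$. Applying Fact 1(b) to each variable in turn yields $|f(e^\nu)|\le1+2\exp(8\Delta\sqrt\varphi)$. ∎

## 4 Hard Instances from Designs

Let $s$ be a sufficiently large integer; asymptotic notation refers to $s\to\infty$. We set
$$q=2^s,\qquad \ell=72s,\qquad N=2^\ell=q^{72},\qquad m=400\ell,\qquad n=2^{m+1}=2q^{28800}.$$
The input distributions use three more parameters:
$$Z=q^{10},\qquad\Lambda=q^{15},\qquad r=q^{68}.$$
Note that $r\Lambda=qZN=q^{83}$.

### 4.1 The Graph

We fix a Nisan–Wigderson design [16], that is, sets $I_1,\dots,I_q\subseteq[m]$ of size $\ell$ with $|I_i\cap I_j|\le s$ for $i\ne j$. To obtain one, split $[m]$ into $\ell$ blocks of size $400$ and consider the sets with one element in each block. A random such set meets a fixed one in at least $s$ elements with probability at most
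$$\binom{72s}{s}400^{-s}\le(72e/400)^s<1/q.$$
So we can choose the $q$ sets greedily, in time $\mathrm{poly}(n)$.

The vertex set of $G$ is $V=\{\mathsf L,\mathsf R\}\times\{0,1\}^m$. The first component of a vertex is its *side*. A *cell of type $j$* is a pair $(j,y)$ with $y\in\{0,1\}^{I_j}$. It *contains* the vertices $(\sigma,x)$ with $x|_{I_j}=y$. There are $N$ cells of each type, and each vertex lies in exactly one cell of each type. Two vertices are adjacent if they are on different sides and lie in a common cell.

### 4.2 The Input Distributions

A *bundle* is a tuple $a=(\sigma,j,w,y_1,\dots,y_\Lambda)$. It consists of a side $\sigma$, a type $j$, a string $w\in\{0,1\}^{[m]\setminus I_j}$, and strings $y_1,\dots,y_\Lambda\in\{0,1\}^{I_j}$. A *random bundle* has uniform $\sigma$ and $j$, followed by independent uniform strings.

The bundle has $\Lambda$ *slots*. The *vertex* of slot $l$ is $(\sigma,x)$, where $x$ equals $y_l$ on $I_j$ and $w$ elsewhere. The *home* of slot $l$ is the cell $(j,y_l)$. The *shadow* of the bundle is the set of cells
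$$\operatorname{Sh}(a)=\{(i,y):\ i\ne j\text{, and $y$ agrees with $w$ on }I_i\setminus I_j\}.$$
Two bundles *clash* if their shadows have a cell in common.

**Observation 1.**

* *(a) A cell that contains the vertex of a slot of $a$ is either the home of that slot or a member of $\operatorname{Sh}(a)$.*
* *(b) Every shadow has at most $q^2$ cells.*
* *(c) A fixed cell lies in the shadow of a random bundle with probability at most $q/N$. A fixed bundle clashes with a random bundle with probability at most $q^3/N=1/(qr)$.*

*Proof.* Part (a) holds by definition. For (b), there are $2^{|I_i\cap I_j|}\le q$ cells of each type $i\ne j$ in the shadow. For (c), use $|I_i\setminus I_j|\ge\ell-s$ and then a union bound. ∎

For a real number $z\in[1,Z]$, the distribution $\mathcal D_z$ is generated as follows. The first three steps are independent.

1. Draw a Poisson list $a_1,\dots,a_R$ of random bundles, with rate $r$.
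2. For each slot, toss a coin that shows heads with probability $z/Z$.
3. Give each cell $c$ an independent *label* $\xi(c)\subseteq\{\mathsf L,\mathsf R\}$, where
$$\Pr[\xi(c)=\{\mathsf L\}]=\Pr[\xi(c)=\{\mathsf R\}]=\frac1{2z^2},\qquad\Pr[\xi(c)=\{\mathsf L,\mathsf R\}]=\frac{z-1}{2z^2}.$$
The label is empty otherwise. A slot is *on* if its coin shows heads and its side belongs to the label of its home.
4. If $a_h$ clashes with another entry of the list, set $X_h=\emptyset$. Otherwise, let $X_h$ consist of the vertices of those slots of $a_h$ that are on and whose home lies in none of the $R$ shadows. Mark $X=X_1\cup\dots\cup X_R$.

A cell is *active* if its label is nonempty. This happens with probability $\pi=\frac{z+1}{2z^2}\le\frac1z$.

The sets $X_h$ are pairwise disjoint. Indeed, suppose two bundles have slots at the same vertex. By Observation 1(a), they clash in the cell of that vertex of any third type.

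The next lemma shows that a tiny change in $z$ changes the answer.

**Lemma 2 (Threshold at $z=1$).** *An input from $\mathcal D_1$ never has a collision. For $z_1=1+\frac{100}{qN}$, an input from $\mathcal D_{z_1}$ has a collision with probability at least $1/15$.*

*Proof.* Suppose that two marked vertices on different sides lie in a cell $c$, and consider the slots that mark them. Their bundles do not clash, so $c$ is not in both shadows. By Observation 1(a), $c$ is the home of one of the slots. Step 4 then guarantees that $c$ lies in no shadow, so it is the home of both. Hence $\xi(c)=\{\mathsf L,\mathsf R\}$, which is impossible when $z=1$.

Now let $z=z_1$ and fix a cell $c$. A bundle is a *candidate* for $c$ if one of its slots has home $c$ and shows heads. Call $c$ *ready* if it lies in no shadow and has, on each side, a candidate that clashes with no other bundle. Readiness is independent of the labels. A ready cell with label $\{\mathsf L,\mathsf R\}$ produces a collision.

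The numbers of candidates on the two sides are independent Poisson variables, each with mean
$$\frac r{2q}\Big(1-\Big(1-\frac z{ZN}\Big)^\Lambda\Big)=\frac12+o(1).$$
By Observation 1(c), the expected number of clashes involving a candidate is $O(1/q)$. The expected number of shadows containing $c$ is at most $q^{-3}$. So $c$ is ready with probability at least $(1-e^{-1/2})^2-o(1)\ge1/7$.

It follows that, with probability at least $1/14$, at least $qN/14$ cells are ready. Each of them independently gets the label $\{\mathsf L,\mathsf R\}$ with probability at least $49/(qN)$. A collision thus occurs with probability at least $(1-e^{-49/14})/14\ge1/15$. ∎

On the other hand, $z$ has no effect on slots with distinct homes. In a list of bundles, call a slot a *repeat* if an earlier slot has the same home.

**Lemma 3 (Dependence on $z$).** *Fix a list of bundles with at most $\Delta$ repeats. The probability of each on/off pattern of its slots is a polynomial in $z$ of degree at most $\Delta$.*

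*Proof.* Groups of slots with different homes are independent. Consider a group of $t$ slots with a common home. The probability that $b\ge1$ specified slots of the group are all on is
$$\frac{z^{b-1}}{2Z^b}\ \text{ if they are on one side,}\qquad\frac{(z-1)z^{b-2}}{2Z^b}\ \text{ if both sides occur.}$$
In either case this is a polynomial of degree $b-1$. By inclusion–exclusion, each pattern of the group has a probability of degree at most $t-1$. Multiplying over the groups proves the lemma. ∎

## 5 The Lower Bound by Degree Reduction

Set
$$T=\Big\lfloor\frac{\sqrt{qn}}{s^2}\Big\rfloor,\qquad d=\Big\lfloor\frac{q^{41.5}}{\sqrt s}\Big\rfloor.$$
Fix any $T$-query algorithm, and let $p(z)$ be its acceptance probability on $\mathcal D_z$. The main work is the following lemma.

**Lemma 4 (Degree Reduction).** *There is a real polynomial $P$ of degree at most $300d$ such that $|p(z)-P(z)|=o(1)$ uniformly on $[1,Z]$.*

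We begin with an informal description. We expand the state of the algorithm as a sum over sets of bundles and keep the sets of size at most $d$. So few bundles rarely have many repeats, so the truncated acceptance probability is nearly a polynomial of degree $O(d)$ in $z$.

The harder part is to show that truncation changes little. When $z\ge Z/2$, active cells are so rare that the effect of the shadows on the labels amounts to a mild reweighting. Clashes are handled by the Mayer expansion, and then Lemma 1 applies. For small $z$ this reasoning fails. But the quantity that controls the truncation error is itself nearly a polynomial of degree $O(d)$. Since it is exponentially small on $[Z/2,Z]$, it stays small on all of $[1,Z]$.

### 5.1 Expanding the State

Given sets $X_1,\dots,X_R$, write $X_B=\bigcup_{h\in B}X_h$. For $A\subseteq[R]$ define
$$\psi_{\tau,A}=\sum_{B\subseteq A}(-1)^{|A\setminus B|}\psi_\tau(X_B).$$
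These are the unique vectors with $\psi_\tau(X_B)=\sum_{A\subseteq B}\psi_{\tau,A}$ for all $B$. We have $\|\psi_{\tau,A}\|\le2^{|A|}$. Also, $\psi_{\tau,A}=0$ if $X_h=\emptyset$ for some $h\in A$. Put
$$\psi_\tau^{\le d}=\sum_{|A|\le d}\psi_{\tau,A},\qquad \eta_{\tau,h}=\sum_{|A|=d,\ h\notin A}\psi_{\tau,A}.$$

**Claim 1.** *If the sets $X_h$ are pairwise disjoint and $X$ is their union, then*
$$\|\psi_T(X)-\psi_T^{\le d}\|\le2\sum_{\tau<T}\Big(\sum_{h\in[R]}\|\eta_{\tau,h}\|^2\Big)^{1/2}.$$

*Proof.* By disjointness, $O_{X_B}=O_{X_A}-2\sum_{h\in B\setminus A}P_{X_h}$ whenever $A\subseteq B$. Substitute this into $\psi_{\tau+1}(X_B)=U_\tau\sum_{A\subseteq B}O_{X_B}\psi_{\tau,A}$. Uniqueness of the expansion gives
$$\psi_{\tau+1,A}=U_\tau\Big(O_{X_A}\psi_{\tau,A}-2\sum_{h\in A}P_{X_h}\psi_{\tau,A\setminus\{h\}}\Big).$$
Summing over $|A|\le d$, we obtain
$$\psi_{\tau+1}^{\le d}=U_\tau\Big(O_X\psi_\tau^{\le d}+2\sum_hP_{X_h}\eta_{\tau,h}\Big).$$
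The projectors $P_{X_h}$ are pairwise orthogonal, so this step increases the error by at most $2(\sum_h\|\eta_{\tau,h}\|^2)^{1/2}$. The initial error is zero. ∎

All the expectations we need have a common form. Fix a time $\tau\le T$, an operator $M$ with $\|M\|\le1$, integers $0\le k_1,k_2\le d$, and an arbitrary finite list $\mathcal E$ of bundles, called the *background*. Define
$$H^{\tau,M,\mathcal E}_{k_1,k_2}(z)=\sum_{k=0}^{2d}\frac{r^k}{k!}\ \mathbb E\,S_k,\qquad S_k=\sum_{\substack{A\cup B=[k]\\|A|=k_1,\ |B|=k_2}}\langle\psi_{\tau,A},M\psi_{\tau,B}\rangle.$$
The expectation is over $k$ independent random bundles $a_1,\dots,a_k$, their coins, and the labels. The sets $X_1,\dots,X_k$ are obtained by applying step 4 to the list consisting of $a_1,\dots,a_k$ followed by $\mathcal E$. The background thus causes clashes and casts shadows, but it contributes no marks to $S_k$.

Since $|S_k|\le3^k4^d$, we have the crude bound
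$$\sum_{k=0}^{2d}\frac{r^k}{k!}\max|S_k|\le(2d+1)(3r)^{2d}4^d\le q^{137d}.\tag{2}$$

Now consider an input from $\mathcal D_z$. Expand the squared norms below and group the pairs $(A,B)$ by $A\cup B$. Fact 2 gives
$$\mathbb E\,\|\Pi\psi_T^{\le d}\|^2=\sum_{k_1,k_2\le d}\mathbb E_{\mathcal E}\,H^{T,\Pi,\mathcal E}_{k_1,k_2}(z),\tag{3}$$
$$\mathbb E\sum_h\|\eta_{\tau,h}\|^2=r\cdot\mathbb E_{\mathcal E,a}\,H^{\tau,I,\mathcal E+a}_{d,d}(z).\tag{4}$$
Here $\mathcal E$ is a Poisson list of rate $r$, and $\mathcal E+a$ is that list with one more random bundle. For (4) we use Fact 2 twice, first for the index $h$ and then for $A\cup B$. The distributions of these backgrounds do not depend on $z$.

### 5.2 Estimating the Terms

The estimates in this subsection are uniform in $\tau$ and in the background.

**Claim 2.** *On $[1,Z]$, every function $H^{\tau,M,\mathcal E}_{k_1,k_2}$ is within $q^{-d}$ of a polynomial of degree at most $300d$.*

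*Proof.* For fixed $a_1,\dots,a_k$, the value $S_k$ is determined by the on/off pattern of their slots. By Lemma 3, the lists with at most $300d$ repeats contribute a polynomial of degree at most $300d$.

To bound the other lists, condition on the types and reveal the at most $2d\Lambda$ homes one at a time. Whatever has been revealed so far, the next slot is a repeat with probability at most $2d\Lambda/N$. The probability of at least $300d$ repeats is therefore at most
$$\binom{2d\Lambda}{300d}\Big(\frac{2d\Lambda}N\Big)^{300d}\le\Big(\frac{4e}{300}\cdot\frac{d\Lambda^2}N\Big)^{300d}\le q^{-150d},$$
because $d\Lambda^2/N\le q^{41.5+30-72}=q^{-1/2}$. By (2), these lists contribute at most $q^{-13d}$ in absolute value. ∎

**Claim 3.** *Let $H=H^{\tau,I,\mathcal E}_{d,d}$. For all $z\in[Z/2,Z]$ we have $|H(z)|\le e^{-602d+o(d)}$.*

*Proof.* We first rewrite $H$ so that the bundles interact only through clashes. We then express it as a coefficient of a generating function and apply Lemma 1.

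*Replacing Shadows by Weights.* Let $\Gamma$ be the graph of clashes among $a_1,\dots,a_k$, and let $\chi$ indicate that $\Gamma$ has no edges. If $\chi=0$, then some $X_h$ is empty. Since $A\cup B=[k]$ in every term, we then have $S_k=0$. So we may insert the factor $\chi$.

For a bundle $a$ with its coins, and for labels $\xi$, let $Y_a(\xi)$ be the set that step 4 assigns to $a$ in the list consisting only of $a$ and $\mathcal E$. Define the weight
$$\lambda_a(\xi)=\mathbf 1[\text{no cell of }\operatorname{Sh}(a)\text{ is active}]\cdot(1-\pi)^{-|\operatorname{Sh}(a)|}.$$
As $\pi\le2q^{-10}$ and $|\operatorname{Sh}(a)|\le q^2$, we have $0\le\lambda_a\le2$.

Fix bundles and coins with $\chi=1$. Let $\xi'$ arise from $\xi$ by emptying the labels of all cells in $\bigcup_{h\le k}\operatorname{Sh}(a_h)$. Then $X_h=Y_{a_h}(\xi')$. Since labels are independent, $\xi'$ is distributed as $\xi$ conditioned on these cells being inactive. The $k$ shadows are disjoint, so the density of this conditional distribution is $\prod_h\lambda_{a_h}(\xi)$. Consequently $H(z)=\mathbb E_\xi H_\xi$, where
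$$H_\xi=\sum_{k=0}^{2d}\frac{r^k}{k!}\,\mathbb E\Big[\chi\cdot\prod_{h=1}^k\lambda_{a_h}(\xi)\cdot S_k\Big]$$
and $S_k$ is now computed from the sets $Y_{a_h}(\xi)$. The inner expectation is over the bundles and their coins.

*Discarding Atypical Labels.* Call $\xi$ *typical* if every type has at most $t=12N/Z=12q^{62}$ active cells. This fails with probability at most $q\,(eN\pi/t)^t\le q\,2^{-t}$. By (2), we always have $|H_\xi|\le4^dq^{137d}$. Since $d\le q^{41.5}$, the atypical labels contribute at most $q^{-d}$. From now on, fix a typical $\xi$ and omit it from $Y_a$ and $\lambda_a$.

*The Generating Function.* Let $W$ be the disjoint union of $V$ and a copy $V'$, and write $Y'$ for the copy of a set $Y\subseteq V$. Define
$$f(X\cup Y')=\langle\psi_\tau(X),\psi_\tau(Y)\rangle\qquad(X,Y\subseteq V).$$
This function has degree at most $2T$ and absolute value at most $1$. In the algebra of Section 3, and for $\theta,\theta'\in\mathbb C$, put
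$$g_a=\lambda_a\cdot\Big(\big(1+\theta([Y_a]-1)\big)\big(1+\theta'([Y_a']-1)\big)-1\Big),\qquad\Xi=\sum_{k\ge0}\frac{r^k}{k!}\,\mathbb E\Big[\chi\prod_{h=1}^kg_{a_h}\Big].$$
The series converges locally uniformly in $(\theta,\theta')$. Multiplying out gives
$$f\Big(\prod_{h=1}^kg_{a_h}\Big)=\prod_{h=1}^k\lambda_{a_h}\sum_{A\cup B=[k]}\theta^{|A|}\theta'^{|B|}\langle\psi_{\tau,A},\psi_{\tau,B}\rangle.$$
So $H_\xi$ is the coefficient of $(\theta\theta')^d$ in the entire function $f(\Xi)$. Let $\rho=e^{301}$. By Cauchy's estimate, it suffices to prove that
$$|f(\Xi)|\le e^{o(d)}\qquad\text{whenever }|\theta|=|\theta'|=\rho.\tag{5}$$
For such $\theta,\theta'$, every $g_a$ is balanced and has norm at most the constant $\beta=16\rho^2$.

*Expanding the Clashes.* Define
$$\nu=\sum_{k\ge1}\frac{r^k}{k!}\,\mathbb E\Big[u(\Gamma)\prod_{h=1}^kg_{a_h}\Big].$$
Condition on any one bundle $a_h$ and its coins. By Observation 1(c), a fixed tree on $[k]$ is contained in $\Gamma$ with probability at most $(qr)^{1-k}$. Fact 3 and Cayley's formula then give
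$$\mathbb E\big[\,|u(\Gamma)|\ \big|\ a_h\text{ and its coins}\big]\le k^{k-2}(qr)^{1-k}.\tag{6}$$
The $k$-th term of $\nu$ therefore has norm at most $r(e\beta)^kq^{1-k}$. For $q\ge2e\beta$ the series converges absolutely, and its sum is balanced.

Substitute (1) for $\chi$ in $\Xi$. The blocks of a partition involve independent bundles, so the expectation factors over the blocks. The exponential formula yields $\Xi=e^\nu$.

*Bounding the Loads.* For $v\in V$, let $b(v)$ be the number of active cells that contain $v$. A given slot of a random bundle has a prescribed type and the vertex $v$ with probability $1/(qn)$. It can be on only if its home is active. Hence
$$r\Pr[v\in Y_a]\le\frac{r\Lambda\,b(v)}{qn}=\frac{q^{82}}n\,b(v).$$
The load of $\prod_hg_{a_h}$ at $v$ is at most $\beta^k\sum_h\mathbf 1[v\in Y_{a_h}]$. With (6), this gives
$$\operatorname{load}_v(\nu)\le r\Pr[v\in Y_a]\sum_{k\ge1}\frac{k^{k-1}}{k!}\beta^kq^{1-k}\le2e\beta\,\frac{q^{82}}n\,b(v).\tag{7}$$
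The same bound holds at the copy of $v$ in $V'$.

Next we show that $b(v)$ is rarely large. Any eight sets of the design have a union of size at least $8\ell-28s$. So eight cells of distinct types have at most $nq^{28}/N^8$ vertices in common. As $\xi$ is typical,
$$\sum_{v:\ b(v)\ge8}b(v)\le8\sum_{v\in V}\binom{b(v)}8\le8q^8\Big(\frac{12N}Z\Big)^8\frac{nq^{28}}{N^8}=O(nq^{-44}).\tag{8}$$

*Applying the Growth Bound.* Take $\varphi=16e\beta\,q^{82}/n\le1$. By (7), a vertex or its copy has load above $\varphi$ only if $b(v)>8$. By (7) and (8), the total load of these elements is $O(q^{38})$. Lemma 1 now gives
$$|f(\Xi)|\le\exp\Big(O\big(Ts\sqrt{q^{82}/n}+q^{38}\big)\Big)=\exp\big(O(q^{41.5}/s)\big)=e^{o(d)}.$$
This proves (5), and with it the claim. ∎

### 5.3 Completing the Proof

*Proof of Lemma 4.* Let $H=H^{\tau,I,\mathcal E}_{d,d}$, and let $\widetilde H$ be its approximating polynomial from Claim 2. By Claim 3, $|\widetilde H|\le e^{-601d}$ on $[Z/2,Z]$ for large $s$.

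The substitution $\zeta=2z/Z-1$ maps $[Z/2,Z]$ to $[0,1]$, and it maps $[1,Z]$ into $[-1,1]$. By Fact 1(b), $|\widetilde H|\le e^{-601d}e^{600d}$ on $[1,Z]$. Thus
$$|H(z)|\le2e^{-d}\qquad\text{for all }z\in[1,Z].$$
This holds for every $\tau$ and every background. By Claim 1, equation (4) and Minkowski's inequality,
$$\Big(\mathbb E_{\mathcal D_z}\|\psi_T(X)-\psi_T^{\le d}\|^2\Big)^{1/2}\le2T\sqrt{2re^{-d}}=o(1).$$
Hence $p(z)=\mathbb E\|\Pi\psi_T^{\le d}\|^2+o(1)$, uniformly in $z$.

By (3) and Claim 2, this expectation is within $(d+1)^2q^{-d}=o(1)$ of a polynomial of degree at most $300d$. Averaging over the background is legitimate because the approximating polynomials are uniformly bounded on $[1,Z]$, by (2). We let $P$ be the real part of the resulting polynomial. ∎

*Proof of Theorem 1.* First let $n=2q^{28800}$, and let $G$ be the graph of Section 4.1.

*Lower Bound.* Suppose that a $T$-query algorithm solves Graph Collision on $G$ with error at most $1/100$. By Lemma 2, $p(1)\le0.01$ and $p(z_1)\ge0.99/15=0.066$. For large $s$, the polynomial of Lemma 4 therefore satisfies $|P|\le2$ on $[1,Z]$ and $P(z_1)-P(1)\ge1/20$. The mean value theorem and Fact 1(a) give
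$$\frac{qN}{2000}\le\max_{[1,Z]}|P'|\le\frac{4\,(300d)^2}{Z-1}.$$
This says that $d^2=\Omega(qNZ)=\Omega(q^{83})$, which contradicts $d^2\le q^{83}/s$. Reducing the error to $1/100$ costs only a constant factor, so
$$Q(\mathrm{GC}_G)=\Omega\Big(\frac{\sqrt{qn}}{s^2}\Big)=\Omega\Big(\frac{n^{1/2+1/57600}}{\log^2n}\Big).$$

*Upper Bound.* There is a collision if and only if some cell has a marked vertex on each side. This is a regular OR–AND–OR formula with $qn$ leaves. Constant-depth regular AND–OR trees with $L$ leaves can be evaluated with $O(\sqrt L)$ quantum queries [6, 13], which gives $O(\sqrt{qn})$.

*Other Values of $n$.* Consecutive values of $2\cdot2^{28800s}$ differ by a constant factor. We take the largest such value not exceeding $n$ and pad the graph with isolated vertices. ∎
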